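# Light charged states in two-dimensional conformal field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unitary two-dimensional conformal field theory with a holomorphic U(1) current must contain charged states, and the weak gravity conjecture in AdS₃ concerns how light they must be. We prove that at large central charge there is a charged primary with $\Delta\le\kappa_*c+o(c)$, where $\kappa_*=\frac1{12}+\frac{\log^2(1+\sqrt2)}{3\pi^2}=1/9.1266\ldots$. Nothing is assumed about the neutral spectrum. The best slope previously proved was $1/6$. We then show that $\kappa_*$ is the exact limit of positivity and modular covariance, even with the full modular group, integer spins and quantized charges. Finally, for every $c$ we find a state with $\Delta/|Q|<1.75\sqrt c$. This establishes the square-root law for which Dyer, Fitzpatrick and Xin found numerical evidence.

## 1 Introduction and statement of results

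#### Flavored partition functions.

Consider a compact unitary conformal field theory (CFT) with a holomorphic current $J$, normalized to level 1. Write $Q=J_0$, $\Delta=L_0+\bar L_0$, $q=e^{2\pi i\tau}$ and $c=(c_L+c_R)/2$. The flavored partition function is
$$
\mathcal Z(\tau,z)=\operatorname{tr}\,q^{L_0-c_L/24}\,\bar q^{\bar L_0-c_R/24}\,e^{2\pi izQ}.
$$
For $\gamma\in\mathrm{SL}(2,\mathbb Z)$ with bottom row $(\ell,d)$ it obeys the universal law [1, 2]
$$
\mathcal Z\Big(\gamma\tau,\frac z{\ell\tau+d}\Big)=e^{\pi i\ell z^2/(\ell\tau+d)}\,\mathcal Z(\tau,z).\tag{1.1}
$$
A phase may appear when $c_L\ne c_R$, but positivity excludes it for $\tau\to-1/\tau$. The Sugawara construction gives $\Delta\ge Q^2/2$.

Our upper bounds use only the line $\tau=i\delta$, $\delta>0$. We define a *charged spectrum* of central charge $c>0$ to be a nonzero positive measure $\mu$ on $\{(\Delta,Q):\Delta\ge Q^2/2\}$ such that
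$$
Z(\delta,z)=\int e^{-2\pi\delta(\Delta-c/12)+2\pi izQ}\,d\mu
$$
converges absolutely for all $\delta>0$ and $z\in\mathbb C$, and
$$
Z(1/\delta,-iz/\delta)=e^{\pi z^2/\delta}\,Z(\delta,z).\tag{1.2}
$$
A *state* is a point of the support of $\mu$. In a CFT every state descends from a primary with the same charge and no larger dimension, so the bounds below also hold for primaries. For a current of level $k$, replace $Q$ by $Q/\sqrt k$.

#### The lightest charged state.

Put
$$
\zeta_*=\log(1+\sqrt2),\qquad \kappa_*=\frac1{12}+\frac{\zeta_*^2}{3\pi^2}=\frac1{9.1266\ldots}.
$$

**Theorem 1 (light charged states).** *There is an absolute constant $A$ with the following property. If $c\ge A$ and $A\sqrt{\log c}\le Q_0\le\sqrt c/50$, then every charged spectrum of central charge $c$ has a state with*
$$
Q_0\le|Q|\le8\pi Q_0,\qquad \Delta\le\kappa_*c+AQ_0\sqrt c .
$$

The smallest choice of $Q_0$ gives a charged state with $\Delta\le\kappa_*c+O(\sqrt{c\log c})$. The theorem also gives states of dimension at most $\kappa_*c+o(c)$ at every charge scale from $\sqrt{\log c}$ up to $o(\sqrt c)$.

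#### Optimality.

Spin and the rest of the modular group do not improve the slope.

**Theorem 2 (large charged gap).** *Let $\kappa<\kappa_*$. For all sufficiently large $c=c_L=c_R$ there is a function $\mathcal Z(\tau,z)$ such that:*

1. *it obeys (1.1) for every $\gamma\in\mathrm{SL}(2,\mathbb Z)$;*
2. *it is the vacuum character plus an integral, against a positive measure, of non-vacuum unitary characters of the left and right Virasoro and U(1) current algebras;*
3. *its spins are integers, and its charges lie in $k^{-1/2}\mathbb Z$ for some integer $k$;*
4. *it has no charged state with $\Delta<\kappa c$.*

Let $\Delta_{\rm ch}(c)$ be the supremum of the charged gap over all charged spectra. Theorems 1 and 2 together give
$$
\lim_{c\to\infty}\Delta_{\rm ch}(c)/c=\kappa_* ,
$$
and the limit is unchanged if conditions 1–3 are imposed.

#### Mass-to-charge ratio.

The last result holds at every central charge.

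**Theorem 3 (square-root law).** *Every charged spectrum has a state with*
$$
\Delta<(1+\sqrt2)\sqrt{\pi c/6}\;|Q| .
$$

The coefficient of $\sqrt c\,|Q|$ is $1.746\ldots$. It cannot be reduced below $1/\sqrt2$ (Sec. 7.1), so the power of $c$ is optimal.

#### Origins of this work.

The weak gravity conjecture [3] asserts that a gauge field coupled to gravity comes with light charged matter. Benjamin, Dyer, Fitzpatrick and Kachru [1] gave the AdS₃ question the form studied here. They proved that at large $c$ there is a charged state with $\Delta\le c/6+O(1)$, and a state with $\Delta/|Q|\lesssim\sqrt\pi\,c/3$. They asked for the optimal bounds, and conjectured from the supersymmetric case that $c/6$ can be replaced by $c/12$.

Dyer, Fitzpatrick and Xin [2] studied both problems numerically. Their extrapolation suggested a charged gap bound $c/\alpha$ with $\alpha>8$, and they found evidence that the ratio bound grows like $\sqrt c$. The numerical ratio bounds in [4] grow linearly.

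Theorems 1 and 2 determine $\alpha$, and Theorem 3 proves the square-root law. Theorem 2 also shows that the conjectured $c/12$ cannot follow from positivity and (1.1) alone.

#### Other related work.

Spectral flow produces charged states whose dimension is proportional to the level [5, 6], so it gives no bound uniform in $k$. Lin and Shao [7] relate the existence of bounds on charged operators to anomalies.

For the lightest primary of any charge, Hellerman's bound $c/6$ [8] was improved analytically to $c/8.503$ in [9], and numerical extrapolation suggests about $c/9.08$ [10]. Such bounds are met by neutral operators and say nothing about charged ones. Chang, Liu and Ma [11] construct discrete unflavored spectra with a gap slightly above $c/12$.

Several of our techniques have earlier sources. The way we control heavy states by light ones follows Hartman, Keller and Stoica [12]. The idea of limiting a linear programming bound by showing that a function and its Fourier transform cannot put their mass in a small ball, through complex analysis in a strip, comes from the determination of the Cohn–Elkies exponent [13]. See [14] for a version for codes. The modular sum in Sec. 5 is a flavored Poincaré series of the kind introduced in [15, 16].

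#### Outline.

Sec. 2 explains the value of $\kappa_*$ heuristically, and the proofs do not depend on it. Sec. 3 constructs the test function. Theorems 1, 2 and 3 are proved in Secs. 4, 5 and 6, and Sec. 7 gives examples. Our Fourier convention is $\widehat G(t)=\int G(x)e^{-2\pi ixt}dx$.

## 2 Physics motivation

Label a state by $Q$ and by a momentum $x$, where $\Delta-c/12=(x^2+Q^2)/2$. Up to a change of modular weight, (1.2) says that the spectrum is its own Fourier transform in $(x,Q)$. The vacuum lies at $x=\pm ia$ with $a^2=c/6$, and its transform is the Cardy density $\cosh2\pi ax$.

Suppose we have a nearly self-dual test function of $x$, positive on the spectrum, for which the states with $x<R$ dominate the sum. These states cannot all be neutral, since a distribution concentrated at $Q=0$ is far from self-dual. We therefore look for the smallest such $R$.

Try a test function $\exp(-2\pi\int p\,dx)$. In the saddle point approximation, self-duality makes $x\mapsto ip(x)$ a conformal map whose square is $x\mapsto-x$. The function must be analytic for $|\operatorname{Im}x|<a$. Beyond $R$ it should just cancel the Cardy growth, so $\operatorname{Re}p=a$ along a cut $x>R$.

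The map therefore exchanges the cuts $\pm x>R$ with the edges of the strip. In the variable $\sinh(\pi x/2a)$ the cut strip is a plane with four slits, starting at $\pm i$ and $\pm\sinh(\pi R/2a)$. It has the required symmetry when $\sinh(\pi R/2a)=1$. This gives
$$
\sin(\pi p/2a)=\sinh(\pi x/2a),\qquad R=2\zeta_*a/\pi,\qquad c/12+R^2/2=\kappa_*c .
$$

## 3 A nearly self-dual test function

### 3.1 The potential

Write $\zeta=s+iv$. Let $\Omega$ be the strip $|v|<\pi/2$ with the real rays $|\zeta|\ge\zeta_*$ removed. This domain is simply connected. Since $\sinh\zeta_*=1$, the principal branch of $w(\zeta)=\arcsin(\sinh\zeta)$ is holomorphic on it. Define
$$
\mathcal U(\zeta)=\int_{i\pi/2}^{\zeta}w(\zeta')\,d\zeta',\qquad U=\operatorname{Re}\mathcal U .
$$

**Lemma 1.** *$U$ extends continuously to the closed strip and is even in $s$ and in $v$. Moreover:*

*(a) $U=0$ on $v=\pm\pi/2$, $U$ is nondecreasing in $|s|$, and $|\nabla U|\le|s|+3$.*

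*(b) $U(iv)=\int_{|v|}^{\pi/2}\operatorname{arsinh}(\sin t)\,dt$. This decreases in $|v|$, at a rate at most $\zeta_*$.*

*(c) For $s\ge0$,*
$$
U(s)=\max_{0\le v\le\pi/2}\big(U(iv)+sv\big).
$$
*The function $U(s)-\pi s/2$ is positive and decreasing on $[0,\zeta_*)$, and vanishes for $s\ge\zeta_*$.*

*(d) We have $U(\zeta)=\int g(\zeta,t)\,d\sigma(t)$, where*
$$
g(\zeta,t)=\log\Big|\coth\frac{\zeta-t}2\Big|,\qquad d\sigma=\frac1\pi\operatorname{arcosh}(\sinh|t|)\,\mathbf 1_{|t|\ge\zeta_*}\,dt .
$$

*Proof.* The function $w$ is odd, is real on $(-\zeta_*,\zeta_*)$, and satisfies $w(iv)=i\operatorname{arsinh}(\sin v)$. This gives (b) and the symmetries. The symmetry in $v$ gives continuity across the cuts.

On the edges of the strip $w$ is purely imaginary, so $U=0$ there. The derivative $\partial_sU=\operatorname{Re}w$ has the sign of $\operatorname{Re}\sinh\zeta=\sinh s\cos v$. Also $|\operatorname{Re}w|\le\pi/2$ and $\sinh|\operatorname{Im}w|\le|\sinh\zeta|\le\cosh s$. This proves (a).

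By (b), the maximum in (c) is attained at $v(s)=\arcsin\min(1,\sinh s)$. Its derivative in $s$ is $v(s)=\operatorname{Re}w(s)=U'(s)$, and the two sides agree at $s=0$. The remaining claims in (c) follow because $v(s)<\pi/2$ for $s<\zeta_*$ and $v(s)=\pi/2$ otherwise.

For $t>\zeta_*$ we have $w(t\pm i0)=\pi/2\pm i\operatorname{arcosh}(\sinh t)$. Since $\partial_vU=-\operatorname{Im}w$, the distributional Laplacian of $U$ is $-2\pi\sigma$. Now $g$ is the Green function of the strip. The difference between the two sides of (d) is therefore harmonic, vanishes on the edges, and has polynomial growth. It is zero by the Phragmén–Lindelöf principle. $\square$

### 3.2 A Blaschke product

For a large real parameter $N$, set
$$
\Phi=e^{-NU},\qquad \widetilde B(\xi)=\sqrt{N/2\pi}\int_{\mathbb R}B(s)\,e^{-iNs\xi}\,ds .
$$
The function $\Phi$ is not holomorphic. We replace it by a holomorphic function using the classical device of discretizing the measure $\sigma$. In this section and in Secs. 4.2–4.3, $C$ denotes absolute constants.

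**Lemma 2.** *For all sufficiently large $N$ there is an even function $B$, holomorphic near the strip $|v|\le\pi/2-1/N$, such that*
$$
N^{-5}e^{-3|\xi|}\,\Phi(\xi)\le B(\xi)\le N^5\,\Phi(\xi),\qquad |\widetilde B(\xi)|\le N^5e^{|\xi|}\,\Phi(\xi).\tag{3.1}
$$
*These bounds hold for all real $\xi$, and for all purely imaginary $\xi$ with $|\xi|\le\pi/2-1/N$.*

*Proof.* Define $t_n\ge\zeta_*$ by $\frac N2\sigma([\zeta_*,t_n])=n$, and put
$$
\Pi(\zeta)=\prod_{n\ge1}\frac{\cosh t_n-\cosh\zeta}{\cosh t_n+\cosh\zeta}
=\prod_{n\ge1}\tanh\frac{t_n-\zeta}2\,\tanh\frac{t_n+\zeta}2 .
$$
Since $\sigma([0,t])=O(t^2)$, the product converges for $|v|<\pi$. It is even, real on the real axis and positive on the imaginary axis.

We have $-\log|\Pi(\zeta)|=\sum_{n,\pm}g(\zeta,\pm t_n)$, and
$$
g(\zeta,t)=\frac12\log\frac{\cosh(s-t)+\cos v}{\cosh(s-t)-\cos v}.\tag{3.2}
$$
Each interval $[t_{n-1},t_n]$ has mass 1 for $\frac N2\sigma$. So the sum differs from $\frac N2\int g\,d\sigma=\frac N2U$ by at most the total variation of $g(\zeta,\cdot)$ on $|t|\ge\zeta_*$.

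For $|v|\le\pi/2$, (3.2) is nonnegative and decreases with $|s-t|$. It is at most $\log2N$ if $|v|\ge1/N$. It is at most $\zeta_*$ if $s=0$ and $|t|\ge\zeta_*$. Hence
$$
\Big|\log|\Pi(\zeta)|+\tfrac N2U(\zeta)\Big|\le2\log2N\qquad\text{for }|v|\le\tfrac\pi2,\text{ if }|v|\ge\tfrac1N\text{ or }s=0.\tag{3.3}
$$
Formula (3.2) also shows that $|\Pi(s+iv)|\le|\Pi(s+i/N)|$ for $|v|\le1/N$.

Now define
$$
B(\zeta)=\frac{\Pi(\zeta+i/N)\,\Pi(\zeta-i/N)}{\cosh^4(\zeta/2)} .
$$
This is positive on both axes. By Lemma 1(a), a vertical shift of at most $1/N$ changes $NU$ by at most $|s|+3$. In the strip, $e^{|s|}/4\le|\cosh(\zeta/2)|^2\le e^{|s|}$. Thus (3.3) gives the lower bound in (3.1), and also
$$
|B(\zeta)|\le CN^4e^{-|s|}\,\Phi(\zeta)\qquad(|v|\le\pi/2-1/N).\tag{3.4}
$$

It remains to bound the even function $\widetilde B$. For real $\xi\ge0$, move the contour down by $v=\min(v(\xi),\pi/2-1/N)$, with $v(\xi)$ as in the proof of Lemma 1(c). By (3.4) and Lemma 1(a),
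$$
|\widetilde B(\xi)|\le CN^{9/2}e^{-N(U(iv)+v\xi)} .
$$
By Lemma 1(b,c), $U(iv)+v\xi\ge U(\xi)-\xi/N$, which gives the required bound.

For $\xi=iv$ with $v\ge0$, integrate along the real axis. There (3.4) and $U(s)-v|s|\ge U(iv)$ give $|\widetilde B(iv)|\le CN^{9/2}\Phi(iv)$. $\square$

## 4 Proof of Theorem 1

### 4.1 A summation formula

Let $a=\sqrt{c/6}$ and $\theta(\delta)=\sum_{m\in\mathbb Z}e^{-\pi\delta m^2}$. Multiplying $Z$ by $\theta^2$ changes its weight and preserves positivity:
$$
\theta(\delta)^2Z(\delta,z)=\int e^{-\pi\delta(x^2+Q^2)+2\pi izQ}\,d\nu(x,Q).
$$
Here $\nu$ is the image of the product of $\mu$ with counting measure on $\mathbb Z^2$, under
$$
x^2=2\Delta-Q^2-a^2+m_1^2+m_2^2 .\tag{4.1}
$$
Since $x^2\ge-a^2$, we may take $x\in[0,\infty)\cup i(0,a]$. For real $y$, let $\nu_y$ be the $x$-marginal of $e^{-\pi(Q-y)^2}\nu$.

**Lemma 3.** *Let $a'>a$. Then $\int e^{-2\pi a'|x|}d\nu_y<\infty$ for every $y$. Suppose that $G$ is even and continuous, and that $G$ and $\widehat G$ are $O(e^{-2\pi a'|x|})$ on the real line, so that both extend holomorphically to $|\operatorname{Im}x|<a'$. Then for all $z\in\mathbb C$,*
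$$
\int G(x)\,e^{-\pi Q^2+2\pi izQ}\,d\nu=e^{-\pi z^2}\int\widehat G(x)\,e^{-\pi Q^2+2\pi zQ}\,d\nu .\tag{4.2}
$$

*Proof.* We have $\theta(1/\delta)^2=\delta\,\theta(\delta)^2$. So (1.2) says that $f=e^{-\pi\delta(x^2+Q^2)+2\pi izQ}$ and its two-dimensional Fourier transform have the same $\nu$-integral.

The operator $-\pi^{-1}\partial_\delta+(2\pi)^{-2}\partial_z^2$ multiplies $f$ by $x^2$. Applying its powers and setting $\delta=1$ proves (4.2) for $G=x^{2n}e^{-\pi x^2}$. Next take
$$
G=\phi_t=e^{-\pi x^2}\cos2\pi tx,\qquad \widehat\phi_t=e^{-\pi t^2}\phi_{it}.
$$
Both sides of (4.2) are entire in $t$, and they have the same Taylor coefficients. Hence (4.2) holds for every $\phi_t$.

Choose $t=iu$ and $z=-iy$ with $u,y$ real. Then
$$
\int e^{-\pi x^2-\pi u^2}\cosh(2\pi ux)\,d\nu_y=\int e^{-\pi x^2}\cos(2\pi ux)\,e^{-\pi Q^2-2\pi iyQ}\,d\nu .
$$
The right side is $O(e^{2\pi a|u|})$. On the left, imaginary $x$ contribute $O(1)$. Therefore
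$$
\int_{x\text{ real}}e^{-\pi(x-u)^2}d\nu_y=O(e^{2\pi a|u|}),\tag{4.3}
$$
with a constant depending on $\mu$ and $y$. Integrating against $e^{-2\pi a'|u|}du$ proves the first claim.

For general $G$ use the Gaussian wave packet expansion
$$
G=\sqrt2\iint V(u,v)\,\varphi_{u,v}\,du\,dv,\qquad \varphi_{u,v}(x)=e^{-\pi(x-u)^2+2\pi ivx},\qquad V(u,v)=\int G\,\overline{\varphi_{u,v}}\,dx .
$$
We have $\widehat\varphi_{u,v}=e^{2\pi iuv}\varphi_{v,-u}$. The decay of $G$ and $\widehat G$, with Parseval's identity, gives $V=O(e^{-2\pi a'\max(|u|,|v|)})$. So the expansion and its Fourier transform remain valid for $|\operatorname{Im}x|<a'$.

Since $G$ is even, we may replace $\varphi_{u,v}$ by its even part $e^{-\pi u^2}\phi_{v-iu}$, for which (4.2) is known. By (4.3) for real $x$, and directly for imaginary $x$,
$$
\int|\varphi_{u,v}(\pm x)|\,d\nu_y=O(e^{2\pi a\max(|u|,|v|)}).
$$
Fubini's theorem therefore applies to both sides of (4.2). $\square$

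Taking $z=-iy$ in (4.2) gives, for every real $y$,
$$
\Big|\int G\,d\nu_y\Big|\le\int|\widehat G|\,d\nu_0 .\tag{4.4}
$$

### 4.2 Heavy states

Set
$$
\alpha=\frac{50Q_0}{\sqrt c}\le1,\qquad b=e^{2\alpha}a,\qquad N=\frac{8b^2}\pi,\qquad \zeta=\frac{\pi x}{2b},\qquad \epsilon=\frac\pi2(1-e^{-\alpha}).
$$
Then $N$ is comparable to $c$, and
$$
N\alpha^2\ge32\pi^3Q_0^2 .\tag{4.5}
$$
By taking $A$ large, we may assume that $N$, $N\alpha^2/\log N$ and $N\epsilon$ exceed any given absolute constant.

Imaginary points of the support of $\nu$ satisfy $|\zeta|\le\frac\pi2e^{-2\alpha}$. So (3.1) applies at $\zeta$ and at $e^{\pm\alpha}\zeta$.

We use the two test functions
$$
G(x)=B(e^{-\beta}\zeta),\qquad \widehat G(x)=e^{\beta}\widetilde B(e^{\beta}\zeta),\qquad \beta\in\{0,\alpha\}.
$$
Both are positive on the support of $\nu$. For real $x$ we have $\Phi(\zeta)\le e^{-2\pi b|x|}$, so by (3.1) both satisfy the hypothesis of Lemma 3.

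Call a point *heavy* if $\zeta$ is real and exceeds $\zeta_1=e^\alpha\zeta_*$, and *light* otherwise. Define
$$
L=\int_{\rm light}\Phi\,d\nu_0,\qquad H=\sup_{y\in\mathbb R}\int_{\rm heavy}e^{\zeta}\,\Phi\,d\nu_y .
$$

**Lemma 4.** $H\le e^{-N\alpha^2/2}L$*, and $L>0$.*

*Proof.* Apply (4.4) with $\beta=\alpha$, and discard the light points on the left. By (3.1),
$$
\int_{\rm heavy}e^{-3\zeta}\,\Phi(e^{-\alpha}\zeta)\,d\nu_y\le CN^{10}\int e^{3|\zeta|}\,\Phi(e^{\alpha}\zeta)\,d\nu_0 .\tag{4.6}
$$
At heavy points, Lemma 1(c) gives
$$
\Phi(e^{-\alpha}\zeta)=e^{N\epsilon\zeta}\,\Phi(\zeta),\qquad \Phi(e^{\alpha}\zeta)\le e^{-N\epsilon\zeta}\,\Phi(\zeta).
$$
At light points $|\zeta|\le3$, and
$$
\Phi(e^\alpha\zeta)\le e^{N\epsilon\zeta_*}\,\Phi(\zeta).
$$
For real $\zeta$ this follows from monotonicity. For imaginary $\zeta$ it follows from Lemma 1(b), because $(e^\alpha-1)|\zeta|\le\epsilon$.

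We may assume $N\epsilon\ge4$. The right side of (4.6) is then finite by Lemma 3, and it does not depend on $y$. Hence $H<\infty$, and
$$
e^{(N\epsilon-4)\zeta_1}H\le CN^{10}\big(e^{N\epsilon\zeta_*}L+H\big).
$$
Now $\epsilon(\zeta_1-\zeta_*)=2\pi\zeta_*\sinh^2(\alpha/2)\ge\alpha^2$. It follows that
$$
H\le CN^{10}e^{-N\alpha^2}(L+H).
$$
The coefficient is at most $\frac12e^{-N\alpha^2/2}$, which proves the inequality. If $L=0$, then $H=0$ and so $\nu=0$, which is excluded. $\square$

### 4.3 Charges of the light states

**Lemma 5.** *If $\Lambda$ is entire and $|\Lambda(z)|\le K\min(1,e^{-\pi\operatorname{Re}z^2})$ on the circle $|z|=\rho$, then $|\Lambda(0)|\le Ke^{-\rho^2}$.*

*Proof.* The function $\log|\Lambda|$ is subharmonic, and the mean of $\max(0,\cos2t)$ over a period is $1/\pi$. $\square$

For $\rho>0$ put
$$
M(\rho)=\frac1L\int_{\rm light}\Phi\,e^{-\pi Q^2}\,e^{2\pi\rho|Q|}\,d\nu\ \ge1 .
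$$
By (4.4) with $\beta=0$, (3.1) and Lemma 4, we have $\int_{\rm light}\Phi\,d\nu_y\le CN^{10}L$ for every $y$. Taking $y=\pm\rho$ gives
$$
M(\rho)\le CN^{10}e^{\pi\rho^2}\qquad\text{for all }\rho>0.\tag{4.7}
$$

For a lower bound, fix $\rho=4\pi Q_0$. By (4.5) and Lemma 4, $e^{\pi\rho^2}H\le L$. Let $\Lambda(z)$ be the common value of the two sides of (4.2) for $G=B(\zeta)$.

On $|z|=\rho$, (3.1) bounds each of the two integrals in (4.2) by
$$
CN^5\big(LM(\rho)+e^{\pi\rho^2}H\big)\le CN^5LM(\rho).
$$
Thus Lemma 5 applies with $K=CN^5LM(\rho)$. Positivity of $B$ and (3.1) give $\Lambda(0)\ge L/(CN^5)$. Therefore
$$
M(\rho)\ge\frac{e^{\rho^2}}{CN^{10}} .\tag{4.8}
$$

The points with $|Q|\le Q_0$ contribute at most $e^{\rho^2/2}$ to $M(\rho)$. The points with $|Q|\ge2\rho$ contribute at most $e^{-4\pi\rho^2}M(2\rho)$, which is at most $CN^{10}$ by (4.7). Since $\rho^2\ge16\pi^2A^2\log c$, these two amounts add up to less than the right side of (4.8) when $A$ is large.

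So the light points with $Q_0<|Q|<8\pi Q_0$ have positive measure. By (4.1), $\mu$ has a state in this charge range with
$$
\Delta\le\frac c{12}+\frac12\Big(\frac{2b\zeta_1}\pi\Big)^2+\frac{Q^2}2
=\frac c{12}+e^{6\alpha}\frac{\zeta_*^2c}{3\pi^2}+\frac{Q^2}2\le\kappa_*c+CQ_0\sqrt c .
$$
This proves Theorem 1. $\square$

#### Remarks.

- The number of light neutral states is unrestricted. They enter only through $L$, which cancels.
- The proof does not use discreteness, integrality, charge quantization or the presence of a vacuum.

## 5 Proof of Theorem 2

Choose $0<r<2\zeta_*/\pi$ with $(1+r^2)/12>\kappa$. In this section
$$
a^2=(c-2)/6,\qquad R=ra .
$$

### 5.1 Removing the Cardy density below $R$

**Lemma 6.** *There is $\beta\in(\frac12,1)$ with the following property. For all large $a$, with $b=\beta a$, there are even real measurable functions $\psi_1,\psi_2$ that vanish on $(-R,R)$, satisfy*
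$$
|\psi_1(x)|\le e^{2\pi b|x|},\qquad |\psi_2(x)-\cosh2\pi ax|\le e^{2\pi b|x|}\qquad(|x|\ge R),
$$
*and obey, for all $\delta>0$,*
$$
\Psi(\delta):=\int\psi_2(x)\,e^{-\pi x^2/\delta}dx=\sqrt\delta\,\Big(e^{\pi a^2\delta}+\int\psi_1(x)\,e^{-\pi\delta x^2}dx\Big).\tag{5.1}
$$

*Proof.* Put $N=8b^2/\pi$ and $\zeta=\pi x/2b$, and let $\zeta_r=\pi r/2\beta$ be the value of $\zeta$ at $x=R$. By Lemma 1(c) we can fix $\beta$ so close to 1 that $\zeta_r<\zeta_*$ and
$$
\eta_0:=\frac{8\beta^2}\pi\Big(U(\zeta_r)-\frac\pi2\zeta_r\Big)-2\pi(1-\beta)r>0 .
$$
Since $U(s)-\pi s/2$ is decreasing,
$$
\Phi(\zeta)\,e^{2\pi a|x|}\le e^{-\eta_0a^2}\qquad(|x|\le R).\tag{5.2}
$$

Let $G$ belong to the real span of the Gaussians $e^{-\pi\delta x^2}$, $\delta>0$. This space is closed under the Fourier transform. Write $\|G\|=\int|G|\,e^{2\pi b|x|}dx$, and let $\|G\|_{\rm out}$ be the same integral over $|x|\ge R$.

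The function $h(\zeta)=G(x)e^{N\mathcal U(\zeta)}$ is holomorphic on $\Omega$ and has Gaussian decay at infinity. On the edges of the strip, $|h|=|G|\le\|\widehat G\|$ by Fourier inversion. On the cuts, $|h|=|G|e^{2\pi b|x|}$. Cauchy's formula gives
$$
h(\zeta)=\frac1{2\pi i}\int_{\partial\Omega}\frac{h(\zeta')\,d\zeta'}{2\sinh\frac12(\zeta'-\zeta)} .
$$
For real $|\zeta|\le\zeta_r$, the kernel is uniformly bounded and uniformly integrable on $\partial\Omega$. Hence
$$
|G(x)|\le C_{r,\beta}\,\Phi(\zeta)\big(\|G\|+\|\widehat G\|\big)\qquad(|x|\le R).
$$

Let $I(G)=\int_{-R}^R|G|\,e^{2\pi a|x|}dx$. By (5.2), for large $a$ both $I(G)$ and $I(\widehat G)$ are at most $\frac14(\|G\|+\|\widehat G\|)$. Also $\|G\|\le I(G)+\|G\|_{\rm out}$, and likewise for $\widehat G$. Combining these inequalities,
$$
I(G)+I(\widehat G)\le\|G\|_{\rm out}+\|\widehat G\|_{\rm out}.
$$

By the Hahn–Banach theorem in the sum of two weighted $L^1$ spaces, there are real functions $f_1,f_2$ with $|f_i|\le e^{2\pi b|x|}$ such that, for every $G$,
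$$
\int_{-R}^R\widehat G\cosh(2\pi ax)\,dx=\int_{|x|\ge R}\big(Gf_1+\widehat Gf_2\big)\,dx .
$$
We may take them to be even. For $|x|\ge R$, set $\psi_1=-f_1$ and $\psi_2=\cosh2\pi ax+f_2$. Since $G(ia)=\int\widehat G\cosh(2\pi ax)\,dx$, we obtain
$$
G(ia)+\int G\psi_1\,dx=\int\widehat G\psi_2\,dx .
$$
For $G=e^{-\pi\delta x^2}$ this is (5.1). $\square$

### 5.2 The Poincaré series

Write $\tau=\tau_1+i\delta$ and let $n=\lceil c\rceil$. For $p\in\mathbb Z^2$ put
$$
Q=\frac{p_1+p_2}{\sqrt{2n}},\qquad \bar Q=\frac{p_1-p_2}{\sqrt{2n}} .
$$
For each residue class $p$ modulo $n$, define
$$
\vartheta_p(\tau,z)=\sqrt\delta\sum_{p'\equiv p\ (n)}q^{Q(p')^2/2}\,\bar q^{\bar Q(p')^2/2}\,e^{2\pi izQ(p')} .
$$

Let $\mathrm{SL}(2,\mathbb Z)$ act on the right by
$$
(f|\gamma)(\tau,z)=e^{-\pi i\ell z^2/(\ell\tau+d)}f\big(\gamma\tau,z/(\ell\tau+d)\big).
$$
For the generators $T:\tau\mapsto\tau+1$ and $S:\tau\mapsto-1/\tau$, Poisson summation gives the usual Weil formulas
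$$
\vartheta_p|T=e^{2\pi ip_1p_2/n}\,\vartheta_p,\qquad
\vartheta_p|S=\frac1n\sum_{p'\bmod n}e^{-2\pi i(p_1p_2'+p_2p_1')/n}\,\vartheta_{p'} .
$$
Both matrices are unitary. So for every $\gamma$ we can write
$$
\vartheta_0|\gamma=\sum_p\omega_p(\gamma)\,\vartheta_p,\qquad |\omega_p(\gamma)|\le1,\qquad \omega_p(S)=1/n .
$$

The function $\vartheta_0$ is fixed by $\Gamma_\infty=\langle-1,T\rangle$. Define
$$
P(\tau,z)=\sum_{\gamma\in\Gamma_\infty\backslash\mathrm{SL}(2,\mathbb Z)}\Psi(\operatorname{Im}\gamma\tau)\,(\vartheta_0|\gamma)(\tau,z).
$$
Because $\psi_2$ vanishes on $(-R,R)$, we have $\Psi(\delta)=O(e^{-\pi R^2/2\delta})$ as $\delta\to0$. The series therefore converges absolutely, and $P$ obeys (1.1).

The nonidentity cosets are represented by $\gamma_{\ell,d}T^m$ with $m\in\mathbb Z$. Here $\gamma_{\ell,d}$ has bottom row $(\ell,d)$, with $0\le d<\ell$ coprime to $\ell$, and $\gamma_{1,0}=S$. The first expression in (5.1) gives
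$$
\Psi(\operatorname{Im}\gamma_{\ell,d}T^m\tau)=\frac2\ell\int_R^\infty\psi_2(u/\ell)\,e^{-\pi u^2\delta-\pi u^2(\tau_1+d/\ell+m)^2/\delta}\,du .
$$
The factor $T^m$ multiplies the coefficient of $\vartheta_p$ by $e^{2\pi imp_1p_2/n}$. We apply Poisson summation in $m$, and use the second expression in (5.1) for the identity coset. The result is
$$
\frac P{\sqrt\delta}=e^{\pi a^2\delta}\vartheta_0+\sum_{p\bmod n}\vartheta_p\sum_{j\in\mathbb Z-p_1p_2/n}\int_R^\infty D_{p,j}(u)\,q^{(u+j/u)^2/4}\,\bar q^{(u-j/u)^2/4}\,du ,\tag{5.3}
$$
where
$$
D_{p,j}(u)=2\psi_1(u)\,\mathbf 1_{p=0,\,j=0}+\frac2u\sum_{1\le\ell\le u/R}\frac{\psi_2(u/\ell)}\ell\sum_d\omega_p(\gamma_{\ell,d})\,e^{2\pi ijd/\ell}.
$$
All sums and integrals converge absolutely, since $|\psi_2(x)|\le2e^{2\pi a|x|}$.

The involution $f(\tau,z)\mapsto\overline{f(-\bar\tau,-\bar z)}$ preserves (1.1), and its effect on (5.3) is to conjugate $D_{p,j}$. Averaging $P$ with its image, we may replace $D_{p,j}$ by its real part.

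The term $\ell=1$ equals $2\psi_2(u)/(nu)$, and each inner sum over $d$ has at most $\ell$ terms. Therefore
$$
\operatorname{Re}D_{p,j}(u)\ge\frac{e^{2\pi au}-2e^{2\pi bu}}{nu}-\frac4R\,e^{\pi au}-2e^{2\pi bu}.
$$
Here $b=\beta a$ with $\beta<1$ fixed, and $n=O(a^2)$. So for large $a$ the right side is positive for all $u\ge ra$.

### 5.3 The spectrum

Put $\mathcal Z=P/(\delta\,|\eta(\tau)|^4)$, where $\eta$ is Dedekind's function. The denominator is modular invariant, so $\mathcal Z$ obeys (1.1).

Each term of (5.3) becomes a Verma character for two copies of $\mathrm{Vir}_{c-1}\times\mathrm U(1)$. The continuous terms have positive density and weights
$$
h=\frac{c-2}{24}+\frac{Q^2}2+\frac{(u+j/u)^2}4,\qquad \bar h=\frac{c-2}{24}+\frac{\bar Q^2}2+\frac{(u-j/u)^2}4 .
$$
Their spins $h-\bar h=p_1p_2/n+j$ are integers. For large $c$ their dimensions satisfy
$$
\Delta\ge\frac{c-2}{12}+\frac{R^2}2=\frac{(c-2)(1+r^2)}{12}>\kappa c .
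$$

The discrete terms have $(h,\bar h)=(Q^2/2,\bar Q^2/2)$ with $p\in n\mathbb Z^2$, so they too have integer spin. The term $p=0$ is neutral, and all the others have $\Delta\ge n/2>\kappa c$.

The identity $1=(1-q)+q$ splits the Verma character of $\mathrm{Vir}_{c-1}$ at weight 0 into the irreducible characters of weights 0 and 1. Thus the discrete terms are positive sums of unitary characters, and the vacuum occurs exactly once. Finally, all charges lie in $(2n)^{-1/2}\mathbb Z$. This proves Theorem 2. $\square$

#### Remarks.

- Expanding $|\eta|^{-4}$ shows that $\mathcal Z(i\delta,z)$ comes from a charged spectrum in the sense of Sec. 1.
- The spectrum is continuous above the gap, and we do not claim that it belongs to a CFT. The $c/12$ conjecture of [1] for actual CFTs remains open. A proof would need further input, such as integrality or the operator product expansion.

## 6 Proof of Theorem 3

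Suppose that every state satisfies $\Delta\ge\lambda|Q|$, for some $\lambda>0$. We show that $\lambda<(1+\sqrt2)\sqrt{\pi c/6}$, which proves the theorem.

Write $Z(\delta)=Z(\delta,0)$, and let $\langle\cdot\rangle$ be the expectation in the probability measure proportional to $e^{-2\pi\Delta}\mu$. By (1.2), the entire function $\Lambda(z)=\langle e^{2\pi izQ}\rangle$ satisfies $\Lambda(z)=e^{-\pi z^2}\Lambda(-iz)$. On $|z|=\rho$, both $|\Lambda(z)|$ and $|\Lambda(-iz)|$ are at most $\langle e^{2\pi\rho|Q|}\rangle$. Since $\Lambda(0)=1$, Lemma 5 gives
$$
\langle e^{2\pi\rho|Q|}\rangle\ge e^{\rho^2}.\tag{6.1}
$$
In particular, the states with $Q\ne0$, and hence with $\Delta>0$, have positive measure.

Take $\rho=t\lambda$ with $0<t<1$. The hypothesis and (1.2) give
$$
\langle e^{2\pi\rho|Q|}\rangle\le\langle e^{2\pi t\Delta}\rangle=e^{\pi tc/6}\,\frac{Z(1-t)}{Z(1)}=e^{\pi tc/6}\,\frac{Z(1/(1-t))}{Z(1)} .
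$$
The function $e^{-\pi c\delta/6}Z(\delta)=\int e^{-2\pi\delta\Delta}d\mu$ is strictly decreasing. So the last ratio is less than $\exp\big(\frac{\pi c}6\frac t{1-t}\big)$. Comparing with (6.1),
$$
\lambda^2<\frac{\pi c}6\,\frac{2-t}{t(1-t)} .
$$
At $t=2-\sqrt2$ the last fraction equals $(1+\sqrt2)^2$. $\square$

## 7 Some examples

### 7.1 Self-dual bosons

For a compact boson at the self-dual radius, a state with momentum $m$ and winding $m'$ has $Q=(m+m')/\sqrt2$ and
$$
\Delta\ge\frac{m^2+m'^2}2\ge\frac{|Q|}{\sqrt2}.
$$
Take $c$ copies, with the current $J=c^{-1/2}\sum_iJ_i$. Every state then satisfies $\Delta\ge\sqrt{c/2}\,|Q|$. So the best coefficient in Theorem 3 lies between $1/\sqrt2$ and $(1+\sqrt2)\sqrt{\pi/6}$. We have not determined it.

### 7.2 Several currents

Suppose there are several orthonormal commuting holomorphic currents, with charge vector $\vec Q$. Our theorems apply to every unit linear combination of them, with constants independent of the number of currents.

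By Theorem 1, the charges of the states with $\Delta\le\kappa_*c+O(\sqrt{c\log c})$ span the whole charge space. By Theorem 3, the closed convex hull of the vectors $\pm\vec Q/\Delta$ contains the ball of radius $(\sqrt2-1)\sqrt{6/(\pi c)}$. This has the form of the convex hull condition of Cheung and Remmen [17].

### 7.3 A non-chiral symmetry

The assumption that the current is holomorphic cannot simply be dropped. As observed in [7], the lightest state charged under the non-anomalous winding symmetry of a compact boson becomes arbitrarily heavy as the radius grows. The holomorphic part of that current also detects the momentum modes, which are light, in agreement with Theorem 3.
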